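# On determining a non-convex obstacle and its impedance from backscattering data over a finite time interval

Claude

*Autonomous unpublished manuscript*

**Abstract.** The inverse backscattering problem for acoustic waves in three dimensions is studied for sound-hard and impedance obstacles. A plane wave is sent from each direction, and only the echo returning in that direction is recorded. Such data are classically known to determine the convex hull of the obstacle. It is shown that they determine every strictly star-shaped obstacle, together with its impedance, among obstacles of arbitrary shape and topology. More generally, they determine every obstacle illuminated from its interior by a convex set. This class contains bodies of any genus and trapping obstacles with several components. The boundaries are only $C^1$, and the impedances are continuous and different from the matched value on a dense set. A finite observation time suffices, and the threshold is sharp for star-shaped obstacles.

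AMS: 35R30, 35L05, 35P25, 78A46

## 1. Introduction

This paper is concerned with how much of an obstacle, beyond its convex hull, can be found from its backscattered echoes.

By an *obstacle* we mean a pair $(D,\gamma)$. Here $D\subset\mathbb R^3$ is a nonempty bounded open set with $C^1$ boundary, the exterior $\Omega=\mathbb R^3\setminus\overline D$ is connected, and $\gamma\ge0$ is continuous on $\partial D$. Let $\nu$ be the unit normal pointing into $\Omega$. The wave satisfies
$$
\partial_t^2u-\Delta u=0\ \text{ in }\Omega\times\mathbb R,\qquad
\partial_\nu u-\gamma\,\partial_tu=0\ \text{ on }\partial D\times\mathbb R .
$$
The case $\gamma\equiv0$ is the sound-hard obstacle.

We define the data through the Laplace transform in time. For $\operatorname{Re}\tau>0$ put $B=\partial_\nu-\tau\gamma$ and
$$
A_\tau(w,v)=\int_\Omega(\nabla w\cdot\nabla v+\tau^2wv)\,dx+\tau\int_{\partial D}\gamma wv\,dS .
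$$
For a bounded linear functional $F$ on $H^1(\Omega)$, let $R_\tau F\in H^1(\Omega)$ be the solution of $A_\tau(R_\tau F,\cdot)=F$. A function $f\in L^2(\partial D)$ is identified with the functional $v\mapsto\int_{\partial D}fv\,dS$.

Given $\omega\in S^2$, the incident field $v=e^{\tau\omega\cdot x}$ produces the scattered field $w=R_\tau Bv$. Green's formula gives $w(r\omega)=\frac{e^{-\tau r}}{4\pi r}(a(\tau,\omega)+o(1))$ as $r\to\infty$, where
$$
a(\tau,\omega)=\int_{\partial D}(v+w)\,Bv\,dS. \tag{1.1}
$$
The *backscattering kernel* $b(\cdot,\omega)$ is the distribution on $\mathbb R$ with Laplace transform $a(\cdot,\omega)$. It is the far field echo, in the direction $\omega$, of the pulse $\delta(t+\omega\cdot x)$. If $D\subset\{|x|<R\}$, it vanishes for $t<-2R$. Hence knowing it for $t<T$ is an observation over a finite time interval.

**Problem.** Suppose that $b(t,\omega)$ is known for $t<T$ and all $\omega\in S^2$. Determine $D$ and $\gamma$ without assuming that $D$ is convex.

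### 1.1. Statement of the results

A surface with $\gamma=1$ does not reflect at normal incidence, to leading order. We assume that every obstacle satisfies the following condition.

**(A)** The set $\{\gamma=1\}$ has no interior point in $\partial D$.

For a compact convex set $Q$ put $d_Q=\operatorname{dist}(\cdot,Q)$. We say that $D$ is *illuminated from $Q$* if
$$
\nu(x)\cdot\nabla d_Q(x)>0\qquad\text{for all }x\in\partial D\setminus Q. \tag{1.2}
$$
Conditions of this type were introduced by Bloom and Kazarinoff [2] in the study of local energy decay.

Two obstacles *agree near $x$* if $x$ has a neighbourhood $U$ with $D_1\cap U=D_2\cap U$ and $\gamma_1=\gamma_2$ on $\partial D_1\cap U$.

**Theorem 1.1.** *Let $(D_1,\gamma_1)$ and $(D_2,\gamma_2)$ satisfy (A). Let $Q$ be a compact convex set containing $\{|x|\le r_0\}$, where $r_0\ge0$, and let $D_1$ be illuminated from $Q$. Assume that*
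$$
b_1(t,\omega)=b_2(t,\omega)\qquad\text{for } t<-2r_0,\ \ \omega\in S^2. \tag{1.3}
$$
*Then the two obstacles agree near every point of $\mathbb R^3\setminus(Q\cup D_1)$, and in particular near every point of $\partial D_1\setminus Q$.*

**Theorem 1.2.** *Assume in addition that the interior of $Q$ is contained in $D_1$ and that $\partial D_1\setminus Q$ is dense in $\partial D_1$. Then $D_1=D_2$ and $\gamma_1=\gamma_2$.*

No geometric condition is imposed on $D_2$. The set $Q$ may have empty interior. Theorem 1.2 covers the following choices of $D_1$.

1. *Strictly star-shaped obstacles*, that is, $x\cdot\nu>0$ on $\partial D_1$. Take $Q=\{|x|\le r_0\}$ with $0\le r_0<\operatorname{dist}(0,\partial D_1)$.
2. *Two strictly convex bodies with disjoint closures.* Take for $Q$ the shortest segment joining them, with the origin placed on it.
3. *Obstacles with $x_3\nu_3>0$ wherever $x_3\ne0$*, whose boundary contains no open piece of the plane $x_3=0$. Take for $Q$ a large disc in that plane. Examples are the solid torus, bodies of any genus, and any finite family of disjoint closed balls with centres in the plane.

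In the first case the observation time is sharp. Every $T>-2\operatorname{dist}(0,\partial D_1)$ suffices, and no $T<-2\operatorname{dist}(0,\partial D_1)$ does (Remark 2.1).

For time-harmonic waves the boundary condition is $\partial_\nu u+ik\gamma u=0$. Let $u^\infty(\omega;-\omega,k)$ be the far field pattern in the direction $\omega$ produced by $e^{-ik\omega\cdot x}$.

**Corollary 1.3.** *Theorems 1.1 and 1.2 remain true if (1.3) is replaced by $u_1^\infty(\omega;-\omega,k)=u_2^\infty(\omega;-\omega,k)$ for $(\omega,k)$ in a nonempty open subset of $S^2\times\,]0,\infty[$.*

We compare these results with earlier work. Majda [11] recovered strictly convex obstacles from high frequency asymptotics. Majda [12] and Lax and Phillips [7] recovered the convex hull of a general obstacle; see also the survey [14]. Christiansen [3] recovered Taylor series of the boundary, and hence certain real analytic obstacles. Li, Liu and Shi [9] proved that backscattering far field data determine both the shape and the impedance of a convex obstacle. Li and Liu [8] proved the near field analogue, again for convex obstacles, with $\gamma=1$ allowed at finitely many points. They describe uniqueness for obstacle backscattering as largely open.

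To our knowledge, uniqueness for star-shaped sound-hard or impedance obstacles was not known, even when both obstacles are smooth and star-shaped. If $Q$ is the convex hull of $\overline{D_1}$, then (1.2) is vacuous and Theorem 1.1 gives the classical determination of the convex hull.

The proof rests on the fact that $b$, with all multiple scattering included, is the far field of one wave of speed $1/2$. The sources of this wave lie at midpoints of chords of the obstacle, and a chord of length $L$ is inactive before time $L$. This delay allows the wave to be continued from infinity into the concave parts of the obstacle.

Several ingredients have precedents. The half-speed picture is the exploding reflector model of seismic imaging [10], where it is a single scattering approximation. Haddar, Kusiak and Sylvester [4] regarded fixed frequency backscattering data as the far field of a source in the convex hull. Midpoint variables also underlie Melin's backscattering transform for potentials [13]. In Lemma 2.3, distance and impedance are read off from energy estimates at large real $\tau$. This is the technique of Ikehata's time domain enclosure method [5, 6].

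Section 2 derives the results from Lemmas 2.1–2.3. Lemma 2.1 locates the sources and is proved in Section 3. Lemma 2.2 is the continuation step and Lemma 2.3 describes the wave near the boundary; both are proved in Section 4. Section 5 states what remains open.

## 2. Proof of Theorems 1.1 and 1.2

### 2.1. Three lemmas

Let $\kappa$ be a real Lipschitz function on $\overline\Omega$, equal to $1$ outside a bounded set, and put $K=\operatorname{supp}(\kappa|_{\partial D})\cup\operatorname{supp}\nabla\kappa$. The basic choice is $\kappa\equiv1$, for which $K=\partial D$. For $\zeta\in\mathbb C^3$ put $e_\zeta=e^{\zeta\cdot x/2}$ and
$$
F_\zeta[u]=\int_{\partial D}\kappa\,(Be_\zeta)\,u\,dS-\int_\Omega\nabla\kappa\cdot(e_\zeta\nabla u-u\nabla e_\zeta)\,dx ,
$$
$$
\widehat S(\zeta,\tau)=F_\zeta[\kappa e_\zeta]+F_\zeta[R_\tau F_\zeta]. \tag{2.1}
$$

Given two obstacles, let $Z_0$ be the compact set of points near which they do not agree, and put
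$$
Z=Z_0\setminus D_1 .
$$
The rest of $Z_0$ lies inside $D_1$, where $D_2$ may have caves. We use $\kappa$ to discard the deep parts of these caves. Suppose that $Z\neq\emptyset$ and fix $\delta>0$. Take a smooth $\chi$ with $\chi=1$ on $[0,1/2]$ and $\chi=0$ on $[1,\infty[$, and set
$$
\kappa_1=1,\qquad
\kappa_2=\begin{cases}\chi(\operatorname{dist}(x,Z)/\delta)&\text{in }\Omega_2\cap D_1,\\ 1&\text{in }\Omega_2\setminus D_1,\end{cases}
\qquad Y=\{x\in Z_0:\operatorname{dist}(x,Z)\le\delta\}. \tag{2.2}
$$
The function $\kappa_2$ is Lipschitz because $\partial D_1\cap\Omega_2\subset Z$.

**Lemma 2.1.** *(i) We have $\widehat S(2\tau\omega,\tau)=a(\tau,\omega)$. Moreover $\widehat S(\zeta,\tau)=\langle S,e^{\zeta\cdot x-\tau t}\rangle$ for a distribution $S$ on $\mathbb R^3\times\mathbb R$ with*
$$
\operatorname{supp}S\subset\Big\{\Big(\frac{x+y}2,t\Big):x,y\in K,\ t\ge|x-y|\Big\}. \tag{2.3}
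$$
*(ii) If $\kappa=1$ near $z$, then near $(z,0)$ the distribution $S$ equals the one defined with $\kappa\equiv1$.*

*(iii) With the choices (2.2) and $d=\operatorname{dist}(\cdot,Y)$,*
$$
\operatorname{supp}(S_1-S_2)\subset\Big\{\Big(\frac{x+y}2,t\Big):x,y\in\partial D_1\cup Y,\ t\ge d(x)+d(y)\Big\}. \tag{2.4}
$$

Let $M$ be the convolution of $S$ with the retarded fundamental solution of $4\partial_t^2-\Delta$. That fundamental solution is supported on $t=2|x|$, and its Laplace transform is
$$
G_\tau(x)=\frac{e^{-2\tau|x|}}{4\pi|x|}.
$$
Thus $(4\partial_t^2-\Delta)M=S$, and $M=0$ for $t<0$. Fix $R$ with $\overline{D_1}\cup\overline{D_2}\subset\{|x|<R\}$.

**Lemma 2.2.** *Make the choices (2.2), and assume that $b_1=b_2$ for $t<T$ in all directions. Let $p\in\mathbb R^3$, $\omega\in S^2$ and $\ell,t_0>0$ satisfy*
$$
|p+\ell\omega|>R,\qquad t_0+2\ell<T+2|p+\ell\omega| . \tag{2.5}
$$
*If $\operatorname{supp}(S_1-S_2)$ does not meet $\{(p+s\omega,t):0\le s\le\ell,\ t\le t_0+2s\}$, then $\operatorname{supp}(M_1-M_2)$ does not meet $\{p\}\times\,]-\infty,t_0[$.*

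Let $\eta\ge0$ be a smooth function of $x$, radial about $p$, with integral $1$ and support in $\{|x-p|<\varrho\}$. Define the indicator function
$$
I(\tau)=\frac{\langle M,\eta(x)e^{-\tau t}\rangle}{c(\tau)},\qquad
c(\tau)=\int\eta(x)\frac{\sinh 2\tau|x-p|}{2\tau|x-p|}\,dx\ \ge1 .
$$

**Lemma 2.3.** *Let $\kappa\equiv1$, $p\in\Omega$ and $r>0$. For all sufficiently small $\varrho$, the following hold as $\tau\to+\infty$.*

*(i) If the ball $\{|x-p|\le r\}$ does not meet $\overline D$, then $I(\tau)=O(e^{-(2r+c)\tau})$ for some $c>0$.*

*(ii) If this ball meets $\overline D$ at exactly one point $x_0$, then*
$$
I(\tau)=\Big(2\,\frac{1-\gamma(x_0)}{1+\gamma(x_0)}+o(1)\Big)\,\tau\int_{\partial D}G_\tau(x-p)\,dS, \tag{2.6}
$$
*and the integral is at least $c\tau^{-2}e^{-2r\tau}$ for some $c>0$.*

### 2.2. Proof of Theorem 1.1

We must show that $Z\subset Q$. Suppose not. Choose $z\in Z$ at which $d_Q$ takes its maximum $\mu>0$ over $Z$. Put $\omega=\nabla d_Q(z)$ and $H=\omega\cdot z$. Then
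$$
H=\max_{x\in Q}\omega\cdot x+\mu>r_0. \tag{2.7}
$$
Since $d_Q\le\mu$ on $Z$, we have $\omega\cdot x\le H$ on $Z$. Call $z'\in Z$ a *top point* if $\omega\cdot z'=H$.

*Step 1.* We show that each top point $z'$ lies on $\partial D_1\cup\partial D_2$, and that
$$
z'+s\omega\in\Omega_1\cap\Omega_2\ \ (s>0),\qquad \nu_j(z')\cdot\omega>0\ \text{ if }z'\in\partial D_j. \tag{2.8}
$$

A top point has the form $q+\mu\omega$, where $q$ maximizes $\omega\cdot x$ on $Q$. Hence $\nabla d_Q=\omega$ on the ray $z'+s\omega$, $s\ge0$. By (1.2), whenever this ray meets $\partial D_1$, it passes transversally from $D_1$ into $\Omega_1$. As $z'\notin D_1$, the open ray lies in $\Omega_1$. It is above the level $H$, so it misses $Z$ and therefore lies in $\Omega_2$ too. It follows that $z'\notin D_1\cup D_2$. Since $z'\in Z_0$, we get $z'\in\partial D_1\cup\partial D_2$.

Suppose that $z'\in\partial D_2$ and $\nu_2(z')\cdot\omega\le0$. Put $\xi=\omega-\varepsilon\nu_2(z')$ with $\varepsilon>0$ small. Then $\xi\cdot\nu_2<0$ and $\xi\cdot\omega>0$, and also $\xi\cdot\nu_1>0$ if $z'\in\partial D_1$. For small $s>0$, the point $z'+s\xi$ thus belongs to $D_2\setminus D_1\subset Z$ and lies above the level $H$. This is impossible, and (2.8) follows.

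In particular, near a top point each $D_j$ is either empty or the region below a $C^1$ graph in the direction $\omega$.

*Step 2.* We show that, for small $\delta$,
$$
\omega\cdot x\le H\ \text{ on }Y,\quad\text{with equality only at top points.} \tag{2.9}
$$

Otherwise there are points $x_n\in Z_0\cap D_1$ with $\omega\cdot x_n\ge H$ which converge to a point $z'\in Z$. This is a top point, and it lies on $\partial D_1$. Move from $x_n$ in the direction $\omega$ to the nearby point $x_n'\in\partial D_1$. Since $\omega\cdot x_n'>H$, the obstacles agree near $x_n'$. As $x_n'\to z'$, we get $z'\in\partial D_2$. So both obstacles are subgraphs near $z'$, and the two graphs coincide near $x_n'$. Hence $x_n\in D_1\cap D_2$ for large $n$, contrary to $x_n\in Z_0$.

We fix such a $\delta$ in (2.2).

*Step 3.* Let $p\in\Omega_1\cap\Omega_2$ and put $r=\operatorname{dist}(p,D_1\cup D_2)$, so that $r\le|p-z|$. We show that, if $p$ is close enough to $z$, then
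$$
\operatorname{supp}(M_1-M_2)\cap\big(\{p\}\times\,]-\infty,4r[\big)=\emptyset. \tag{2.10}
$$

We apply Lemma 2.2 with $T=-2r_0$, $t_0=4r$ and a fixed $\ell>R$. Since $|z+\ell\omega|\ge H+\ell$, (2.7) gives (2.5) for $p$ near $z$. It remains to exclude sources at $(p+s\omega,t)$ for $t\le4r+2s$.

Consider first small $s$. The graph description near $z$ gives a constant $c>0$ such that
$$
\operatorname{dist}(p+s\omega,\partial D_j)\ge c(r+s),\qquad j=1,2,
$$
whenever $|p-z|$ and $s$ are small. Suppose that $(p+s\omega,t)\in\operatorname{supp}S_j$ with $t\le4r+2s$. By (2.3), $p+s\omega$ is the midpoint of two points $x,y\in K_j$ with $|x-y|\le4(r+s)$. They are near $z$, where $K_j$ coincides with $\partial D_j$. Because $\partial D_j$ is $C^1$, their midpoint lies within $o(|x-y|)$ of $\partial D_j$. This contradicts the last display when $r+s$ is small. So there is $s_0>0$ such that no source occurs for $0\le s\le s_0$ and $|p-z|\le s_0$.

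Consider next $s_0\le s\le\ell$. By (2.9) we have $d(x)\ge\omega\cdot x-H$ for every $x$. Equality holds only on the closed rays issuing from top points in the direction $\omega$. Suppose that $(z+s\omega,t)\in\operatorname{supp}(S_1-S_2)$ with $t\le2s$. The points $x,y$ supplied by (2.4) satisfy
$$
2s\ge d(x)+d(y)\ge\omega\cdot(x+y)-2H=2s .
$$
Hence both lie on such rays. They also belong to $\partial D_1\cup Y$, so they are top points by (2.8) and (2.9). This forces $s=0$.

The compact set $\{(z+s\omega,t):s_0\le s\le\ell,\ 0\le t\le2s\}$ therefore has positive distance from $\operatorname{supp}(S_1-S_2)$. It remains disjoint from that support when $z$ is replaced by a nearby $p$ and $2s$ by $4r+2s$. This proves (2.10).

*Step 4.* We have $\kappa_2=1$ near $z$. By Lemma 2.1(ii) and finite propagation speed, $M_2$ is unchanged near $(z,0)$ if $\kappa_2$ is replaced by $1$. We make this replacement. For $p$ near $z$ and small $\varrho$, (2.10) shows that $\int(M_1-M_2)\eta\,dx$ is supported in $t\ge3r$. Hence
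$$
I_1(\tau)-I_2(\tau)=O(e^{-5r\tau/2}). \tag{2.11}
$$

Suppose that a point $x_*\in\partial D_1$ near $z$ does not belong to $\overline{D_2}$. By (A) and continuity, after moving $x_*$ slightly we may assume that $\gamma_1\ne1$ near $x_*$. Take $p'\in\Omega_1$ very close to $x_*$, let $x_0$ be a point of $\overline{D_1}$ nearest to $p'$, and put $p=(p'+x_0)/2$. The ball $\{|x-p|\le r\}$ meets $\overline{D_1}$ only at $x_0$ and misses $\overline{D_2}$. Lemma 2.3 then gives $|I_1-I_2|\ge c\tau^{-1}e^{-2r\tau}$ for large $\tau$, which contradicts (2.11).

Thus $\partial D_1\subset\overline{D_2}$ near $z$. The same argument gives $\partial D_2\subset\overline{D_1}$ near $z$. So $z$ lies on both boundaries, and each graph lies on or below the other. Hence $D_1=D_2$ near $z$.

The construction of $p$ also shows that points $x_0$ as in Lemma 2.3(ii) are dense in this common boundary. For each of them, the ratio of the two integrals in (2.6) tends to $1$. So (2.11) yields
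$$
\frac{1-\gamma_1(x_0)}{1+\gamma_1(x_0)}=\frac{1-\gamma_2(x_0)}{1+\gamma_2(x_0)} .
$$
By continuity $\gamma_1=\gamma_2$ near $z$. The obstacles therefore agree near $z$, contrary to $z\in Z$. $\square$

### 2.3. Proof of Theorem 1.2 and Corollary 1.3

By Theorem 1.1, the open set $D_2\cap\Omega_1$ is contained in $Q$. It is then contained in the interior of $Q$, hence in $D_1$, so it is empty. This gives $\Omega_1\subset\Omega_2$.

Theorem 1.1 and the density assumption also give $\partial D_1\subset\partial D_2$. Thus $\Omega_1$ is open and closed in the connected set $\Omega_2$, and $D_1=D_2$. The impedances agree on a dense subset of the boundary, hence everywhere. This proves Theorem 1.2.

For the corollary we use the standard limiting absorption principle. The holomorphic function $a(\cdot,\omega)$ extends continuously to $\tau=-ik$, $k>0$, with value $4\pi u^\infty(\omega;-\omega,k)$, and this value is real analytic in $\omega$. The hypothesis thus gives $a_1(-ik,\omega)=a_2(-ik,\omega)$ for all $\omega$ and all $k$ in an interval. By the reflection principle and the identity theorem, $a_1=a_2$ for $\operatorname{Re}\tau>0$. Hence (1.3) holds. $\square$

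**Remark 2.1.** By Lemma 2.1(i), $b(\cdot,\omega)$ is the image of $S$ under $(x,t)\mapsto t-2\omega\cdot x$. If $Z_0\subset\{|x|\le r_1\}$, then $d(x)\ge\omega\cdot x-r_1$, and (2.4) gives $b_1=b_2$ for $t<-2r_1$. A small deformation of $D_1$ near a boundary point closest to the origin now proves the sharpness stated in Section 1.1.

## 3. Proof of Lemma 2.1

### 3.1. Preliminaries

Write $\sigma=\operatorname{Re}\tau$. We use the multiplier $\bar\tau$ of Bamberger and Ha Duong [1] together with an Agmon weight. Let $\varphi$ be real, bounded and Lipschitz, with $|\nabla\varphi|\le\theta<1$. Since $\gamma\ge0$ and $2|\tau||w||\nabla w|\le|\nabla w|^2+|\tau|^2|w|^2$, we have
$$
\operatorname{Re}\big(\bar\tau A_\tau(w,e^{2\sigma\varphi}\bar w)\big)\ge\sigma(1-\theta)\int_\Omega e^{2\sigma\varphi}\big(|\nabla w|^2+|\tau|^2|w|^2\big)\,dx. \tag{3.1}
$$
With $\varphi=0$, this shows that $R_\tau$ exists and is holomorphic in $\tau$. It is symmetric because $A_\tau$ is.

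Let $F$ be supported in a compact set $X$, and let $X'$ be bounded and open. Take $\varphi=\theta(\operatorname{dist}(\cdot,X)-\varepsilon)_+$, truncated at a large value. Then $\varphi=0$ near $X$, and (3.1) gives, for $\sigma\ge1$,
$$
\|R_\tau F\|_{H^1(\Omega\cap X')}\le C|\tau|\,e^{-\theta\sigma(\operatorname{dist}(X,X')-\varepsilon)}\|F\|. \tag{3.2}
$$

We also use the Paley–Wiener–Schwartz theorem in the following form [15, Section 7.4]. Let $X$ be a closed ball. Suppose that a holomorphic function on $\mathbb C^3\times\{\sigma>1\}$ is bounded by
$$
C(1+|\zeta|+|\tau|)^N\exp\Big(\max_{x\in X}\operatorname{Re}\zeta\cdot x-L\sigma\Big).
$$
Then it is the Laplace transform of a distribution supported in $X\times[L,\infty[$.

### 3.2. Proof of (i) and (ii)

For $\zeta=2\tau\omega$ we have $\Delta e_\zeta=\tau^2e_\zeta$. Integration by parts gives $F_\zeta[v]=-A_\tau(\kappa e_\zeta,v)$ for every $v\in H^1(\Omega)$ with bounded support. Hence $u=\kappa e_\zeta+R_\tau F_\zeta$ is the total field, for any $\kappa$, and $\widehat S=F_\zeta[u]$.

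Replacing $\kappa$ by $1$ changes $F_\zeta[u]$ by $A_\tau((\kappa-1)e_\zeta,u)$. This vanishes, because $u$ is a weak solution and $\kappa-1$ has bounded support. For $\kappa\equiv1$, $F_\zeta[u]$ is (1.1). Thus $\widehat S(2\tau\omega,\tau)=a(\tau,\omega)$.

Now let $\zeta$ be arbitrary. The first term of (2.1) is
$$
F_\zeta[\kappa e_\zeta]=\int_{\partial D}\kappa^2\Big(\frac{\nu\cdot\zeta}2-\tau\gamma\Big)e^{\zeta\cdot x}\,dS-\int_\Omega|\nabla\kappa|^2e^{\zeta\cdot x}\,dx. \tag{3.3}
$$
It is the transform of a distribution supported in $K\times\{0\}$.

For the second term, take a finite smooth partition of unity $\{\chi_i\}$ near $K$, with $\chi_i$ supported in the open ball of radius $\varepsilon$ about a point $x_i\in K$. Put $F^i[u]=F_\zeta[\chi_iu]$. The second term is the sum of the functions $F^k[R_\tau F^i]$. By (3.2), each is bounded by
$$
C(1+|\zeta|+|\tau|)^3\exp\Big(\operatorname{Re}\zeta\cdot\frac{x_i+x_k}2+\varepsilon|\operatorname{Re}\zeta|-\sigma L_{ik}\Big), \tag{3.4}
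$$
with $L_{ik}=\theta(|x_i-x_k|-3\varepsilon)$. It is therefore the transform of a distribution supported where $|x-(x_i+x_k)/2|\le\varepsilon$ and $t\ge L_{ik}$. The sum does not depend on $\varepsilon$ or $\theta$. Letting $\varepsilon\to0$ and $\theta\to1$ proves (2.3).

For (ii), suppose that $\kappa=1$ within distance $2\alpha$ of $z$. Use one partition for both choices of $\kappa$, with $\theta=1/2$ and $\varepsilon$ much smaller than $\alpha$. The distributions given by (3.3) agree near $(z,0)$. The terms with both $x_i$ and $x_k$ within $\alpha$ of $z$ are identical. For every other term,
$$
\Big|\frac{x_i+x_k}2-z\Big|+\frac{|x_i-x_k|}2\ge\alpha ,
$$
so its support stays away from $(z,0)$.

### 3.3. Proof of (iii)

The definitions give two facts.

(a) The set $\Omega_1\setminus Z$ is contained in $\Omega_2\setminus Z$. It is open and closed there, since $\partial D_1\cap\Omega_2\subset Z$.

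(b) We have $K_1\cup K_2\subset\partial D_1\cup Y$. Outside $Y$, both functionals $F_\zeta$ are given by integration against $Be_\zeta$ over the common boundary $\partial D_1\setminus Z$. Indeed, every other point of $\partial D_2\setminus Y$ lies in $D_1$ at distance greater than $\delta$ from $Z$, where $\kappa_2=0$.

By (b), the difference of the terms (3.3) comes from a distribution supported in $Y\times\{0\}$.

Use one partition of unity near $K_1\cup K_2$. It suffices to show that the difference of the two $(i,k)$ terms satisfies (3.4) with
$$
L_{ik}=\theta\big(d(x_i)+d(x_k)-11\varepsilon\big), \tag{3.5}
$$
and possibly a higher polynomial factor.

If $d(x_i)\le4\varepsilon$ or $d(x_k)\le4\varepsilon$, then $|x_i-x_k|\ge d(x_i)+d(x_k)-8\varepsilon$. In this case each term separately satisfies the required bound.

Suppose that both distances exceed $4\varepsilon$. By (b), the functionals $F^i$ and $F^k$ are the same for the two obstacles. Put $w_1=R_{1,\tau}F^i$ and $w_2=R_{2,\tau}F^k$. Choose a smooth $\lambda$ with $\lambda=0$ where $d\le\varepsilon$ and $\lambda=1$ where $d\ge2\varepsilon$.

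By (a), the extension of $\lambda w_1$ by zero belongs to $H^1(\Omega_2)$, and $\lambda w_2$ defines an element of $H^1(\Omega_1)$. By symmetry of $R_{2,\tau}$, the difference of the two terms is
$$
\begin{aligned}
F^k[w_1]-F^i[w_2]&=A_{2,\tau}(w_2,\lambda w_1)-A_{1,\tau}(w_1,\lambda w_2)\\
&=\int_{\Omega_1}\nabla\lambda\cdot(w_1\nabla w_2-w_2\nabla w_1)\,dx .
\end{aligned}
$$
The boundary integrals cancel because $\gamma_1=\gamma_2$ on $\partial D_1\setminus Z$. The last integrand is supported where $d\le2\varepsilon$. Applying (3.2) to $w_1$ and $w_2$ gives (3.5). Letting $\varepsilon\to0$ and $\theta\to1$ proves (2.4). $\square$

## 4. Proof of Lemmas 2.2 and 2.3

### 4.1. Proof of Lemma 2.2

In this subsection $S$, $M$ and $a$ denote the differences of the quantities for the two obstacles.

*Step 1.* We show that
$$
M=0\quad\text{for } |x|>R,\ \ t<T+2|x|. \tag{4.1}
$$
This is the classical support property of radiation fields, and we recall its proof.

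Let $P$ be a spherical harmonic of degree $l$. For $|m|<R<r$, the addition theorem gives
$$
\int_{S^2}G_\tau(r\xi-m)P(\xi)\,d\xi=\frac{\tau}{2\pi}\,k_l(2\tau r)\int_{S^2}e^{2\tau\xi\cdot m}P(\xi)\,d\xi ,
$$
where the modified spherical Bessel function $k_l(s)$ is $e^{-s}/s$ times a polynomial in $1/s$. By Lemma 2.1(i), the Laplace transform of $\int_{S^2}M(r\xi,t)P(\xi)\,d\xi$ is therefore
$$
\frac\tau{2\pi}\,k_l(2\tau r)\int_{S^2}a(\tau,\xi)P(\xi)\,d\xi .
$$
The integral is the transform of a distribution supported in $t\ge T$. The factor in front acts by a delay of $2r$ and by integrations from $-\infty$. So every spherical harmonic coefficient of $M$ vanishes for $t<T+2r$, which proves (4.1).

*Step 2.* Fix $0<t_1<t_2<t_0$, and choose $c>2$ with $t_2+c\ell\le t_0+2\ell$. Take a smooth function $\beta$ such that
$$
\beta=0\ \text{ for }t\le t_1,\qquad 0\le\beta'\le1/c,\qquad \beta'=1/c\ \text{ for }t\ge t_2 .
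$$
Write $x=p+s\omega+x'$ with $x'\perp\omega$. For $\Lambda>0$ put
$$
\Phi=s-\Lambda|x'|^2-\beta(t),\qquad N=\{s\le\ell,\ t\ge0,\ \Phi\ge0\}.
$$
On the compact set $N$ we have $s\ge0$, $|x'|^2\le\ell/\Lambda$ and $t\le t_2+cs\le t_0+2s$. For large $\Lambda$, the hypothesis of the lemma shows that $N$ misses $\operatorname{supp}S$. Also, by (2.5) and (4.1), $N\cap\{s=\ell\}$ misses $\operatorname{supp}M$.

Suppose that $N$ meets $\operatorname{supp}M$, and take a point of the intersection at which $\Phi$ is largest. At this point $s<\ell$. Since $\operatorname{supp}M\subset\{t\ge0\}$, the point is a local maximum of $\Phi$ on $\operatorname{supp}M$. Near it, $(4\partial_t^2-\Delta)M=0$. The level surface of $\Phi$ is non-characteristic, because $|\nabla_x\Phi|\ge1>2|\partial_t\Phi|$.

Holmgren's theorem [15, Theorem 8.6.5] says that a distribution solution vanishing on one side of a non-characteristic surface vanishes near that surface. This is a contradiction. Hence $\operatorname{supp}M$ misses $N$, which contains $\{p\}\times[0,t_1]$. As $t_1<t_0$ was arbitrary, the lemma follows. $\square$

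### 4.2. A positive measure

From now on $\kappa\equiv1$ and $\tau\ge1$ is real. The symbols $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2(\partial D)$.

Combine (3.1) with the trace inequality $\tau\|v\|^2\le C\int_\Omega(|\nabla v|^2+\tau^2v^2)\,dx$. For $\varphi$ with Lipschitz constant $\theta<1$, which may be truncated away from $\partial D$, we obtain
$$
\|e^{\tau\varphi}R_\tau f\|\le C_\theta\,\tau^{-1}\|e^{\tau\varphi}f\|. \tag{4.2}
$$

Testing the equation with the negative part of $R_\tau f$ shows that $f\ge0$ implies $R_\tau f\ge0$. Thus $(R_\tau f,h)$ is a positive bilinear form on $C(\partial D)$. Approximation by products of partitions of unity extends it to a positive functional on $C(\partial D\times\partial D)$. So there is a positive measure $\rho_\tau$ with
$$
(R_\tau f,h)=\iint f(x)h(y)\,d\rho_\tau(x,y).
$$

Given $\theta<1$, choose finitely many vectors $\xi_n$ with $|\xi_n|<1$ and $\theta|x|\le\max_n\xi_n\cdot x$ for all $x$. Apply (4.2) with $\varphi=-\xi_n\cdot x$ and sum over $n$. For continuous $h\ge0$ this gives
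$$
\iint h(x)h(y)\,e^{\theta\tau|x-y|}\,d\rho_\tau\le C_\theta\,\tau^{-1}\|h\|^2. \tag{4.3}
$$

Put $\psi=c(\tau)^{-1}G_\tau*\eta$ and $m=(x+y)/2$. Then
$$
I(\tau)=\int_{\partial D}\Big(\frac12\partial_\nu\psi-\tau\gamma\psi\Big)dS+\iint B_xB_y[\psi(m)]\,d\rho_\tau . \tag{4.4}
$$
Indeed, $I(\tau)=\langle S,\psi e^{-\tau t}\rangle$. As functionals of $\psi$, this expression and the right side of (4.4) are compactly supported distributions, and by (2.1) they agree on all exponentials $e^{\zeta\cdot x}$.

By the mean value theorem for $\Delta-4\tau^2$, we have $\psi(m)=G_\tau(m-p)$ for $|m-p|\ge\varrho$. The derivatives of $\psi$ of order at most two are bounded on $\mathbb R^3$, uniformly in $\tau$.

### 4.3. Localization and proof of Lemma 2.3(i)

Call a quantity *negligible* if it is $O(e^{-(2r+c)\tau})$ for some $c>0$. For $x,y\in\partial D$,
$$
2|m-p|+|x-y|\ge2\max(|x-p|,|y-p|). \tag{4.5}
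$$
The right side exceeds $2r$, except at $x=y=x_0$ in case (ii). In particular, every chord with midpoint $p$ is longer than $2r$. By compactness, the same holds for every chord with $|m-p|\le\varrho$, once $\varrho<r$ is small enough.

Let $W$ be a compact subset of $\partial D\times\partial D$, not containing $(x_0,x_0)$ in case (ii). Treating $|m-p|\le\varrho$ and $|m-p|\ge\varrho$ separately, we find $\theta<1$ and $c>0$ such that
$$
|B_xB_y[\psi(m)]|\le C\tau^2e^{-(2r+c)\tau}e^{\theta\tau|x-y|}\quad\text{on }W .
$$
By (4.3) with $h=1$, the contribution of $W$ to (4.4) is negligible. So is the part of the first integral taken away from $x_0$. In case (i) this covers both integrals entirely, which proves (i).

### 4.4. Proof of Lemma 2.3(ii)

Put $g(x)=e^{-\tau|x-p|}$ and $\gamma_0=\gamma(x_0)$. The part of $\partial D$ within $1/\tau$ of $x_0$ gives $\|g\|^2\ge c\tau^{-2}e^{-2r\tau}$. The part outside any fixed neighbourhood of $x_0$ is negligible. Hence
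$$
\int_{\partial D}G_\tau(x-p)\,dS=(1+o(1))\frac{\|g\|^2}{4\pi r}, \tag{4.6}
$$
which gives the lower bound in the lemma.

*Step 1.* We show that $J=(R_\tau g,g)$ satisfies
$$
\frac{\tau J}{\|g\|^2}\longrightarrow\frac1{1+\gamma_0}. \tag{4.7}
$$
Choose coordinates with $x_0=0$ and $\nu(x_0)=e_3$. Given $\varepsilon>0$, take a small cylinder about $x_0$ in which $\Omega$ is $\{x_3>q(x')\}$, with $|\nabla q|\le\varepsilon$ and $|\gamma-\gamma_0|\le\varepsilon$. Let $\Gamma$ be the part of $\partial D$ in this cylinder, and put $w=R_\tau g$.

For the upper bound, apply the one-dimensional inequality
$$
\tau u(0)^2\le\coth(\tau L)\int_0^L(u'^2+\tau^2u^2)\,ds
$$
to $w$ on vertical segments of a fixed small length $L$. For large $\tau$ we get
$$
J=A_\tau(w,w)\ge(1+\gamma_0-C\varepsilon)\,\tau\,\|w\|_{L^2(\Gamma)}^2 .
$$
By (4.2) we also have $J\le\|g\|\,\|w\|_{L^2(\Gamma)}+o(\tau^{-1}\|g\|^2)$. These two inequalities give
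$$
\limsup_{\tau\to\infty}\ \tau J/\|g\|^2\le(1+\gamma_0-C\varepsilon)^{-1}.
$$

For the lower bound, put $v=\chi_0e^{-\tau\phi}$, where
$$
\phi(x)=|p-(x',q(x'))|+x_3-q(x').
$$
The function $\phi$ is $C^1$ and $\nabla\phi(x_0)=e_3$. On $\overline\Omega$ it exceeds $r$ except at $x_0$. Choose the cutoff $\chi_0$ equal to $1$ near $x_0$ and supported in the part of the cylinder where $|\nabla\phi-e_3|\le\varepsilon$. Terms coming from $\{\chi_0\ne1\}$ are negligible. Integration in $x_3$ gives, for large $\tau$,
$$
A_\tau(v,v)\le(1+\gamma_0+C\varepsilon)\,\tau\|g\|^2,\qquad (g,v)=(1+o(1))\|g\|^2 .
$$
Since $(g,v)^2=A_\tau(w,v)^2\le J\,A_\tau(v,v)$, we obtain
$$
\liminf_{\tau\to\infty}\ \tau J/\|g\|^2\ge(1+\gamma_0+C\varepsilon)^{-1}.
$$
Letting $\varepsilon\to0$ proves (4.7).

*Step 2.* We replace the midpoint kernel by a product. Write
$$
e^{-2\tau|m-p|}=g(x)g(y)e^{\tau E},\qquad E=|x-p|+|y-p|-2|m-p| .
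$$
On a small neighbourhood $V$ of $(x_0,x_0)$ we have $0\le E\le C|x-y|^2\le|x-y|/4$. Hence, on $V$,
$$
0\le e^{\tau E}-1\le C\tau|x-y|^2e^{\tau|x-y|/4}\le C'\tau^{-1}e^{\tau|x-y|/2}.
$$
The integral of $g(x)g(y)$ outside $V$ is negligible. So (4.3) with $h=g$, together with (4.7), gives
$$
\iint_Ve^{-2\tau|m-p|}\,d\rho_\tau=J+O(\tau^{-2}\|g\|^2)=\frac{1+o(1)}{1+\gamma_0}\,\tau^{-1}\|g\|^2. \tag{4.8}
$$

*Step 3.* We have $p-x_0=r\nu(x_0)$. Differentiating $G_\tau$ therefore gives, as $x,y\to x_0$ and $\tau\to\infty$,
$$
\frac12\partial_\nu\psi-\tau\gamma\psi=\frac{\tau}{4\pi r}\big(1-\gamma_0+o(1)\big)g(x)^2,
$$
$$
B_xB_y[\psi(m)]=\frac{\tau^2}{4\pi r}\big((1-\gamma_0)^2+o(1)\big)e^{-2\tau|m-p|}.
$$
By Section 4.3, we may restrict (4.4) to an arbitrarily small $V$. Since $\rho_\tau$ is positive, (4.8) controls the error terms as well as the main term. We obtain
$$
I(\tau)=\frac{\tau\|g\|^2}{4\pi r}\Big(1-\gamma_0+\frac{(1-\gamma_0)^2}{1+\gamma_0}+o(1)\Big)
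=\frac{\tau\|g\|^2}{4\pi r}\Big(2\,\frac{1-\gamma_0}{1+\gamma_0}+o(1)\Big).
$$
With (4.6), this is (2.6). $\square$

## 5. Conclusions and further problems

Backscattering data over a finite time interval determine a strictly star-shaped sound-hard or impedance obstacle, together with its impedance, among all obstacles satisfying (A). The same holds for every illuminated obstacle as in Theorem 1.2. Multiple reflections, trapped rays and diffraction enter the proof only through the travel time bounds (2.3) and (2.4).

The problem is not settled here for arbitrary shapes. The proof needs a straight escaping ray from the outermost points where two obstacles differ, and inside a bent cavity there may be none. For such an obstacle, Theorem 1.1 determines only the part of the boundary lying outside a convex set from which it is illuminated.

Two further questions remain. One is to remove condition (A), which requires terms beyond the leading one in (2.6). The other is to extend the argument to the Maxwell system with the Leontovich boundary condition and to linear elasticity.
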